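\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}

\begin{document}

\title[Global uniqueness and volume minimality]{On Global Uniqueness and Volume Minimality of Conformally Compact Einstein Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a half conformally flat, non-positively curved conformally compact Einstein (CCE) metric on the $4$-ball is the only CCE metric on the ball with its conformal infinity. The competing metric is subject to no condition of curvature, symmetry or closeness. In particular, Pedersen's metric is the unique CCE metric on the ball filling the Berger sphere $\lambda\sigma_1^2+\sigma_2^2+\sigma_3^2$ for every $\lambda\geq\frac12$, a range containing all Berger spheres of negative Yamabe constant. This follows from a result in all dimensions: a non-positively curved CCE metric on the ball has the least renormalized volume among all spin CCE manifolds with the same conformal infinity. If its curvature is negative, it is the only minimizer.
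\end{abstract}

\maketitle

\section{Introduction}

Let $\hat g$ be a metric on the sphere $\mathbb S^n$, $n\geq3$. This paper concerns the uniqueness of conformally compact Einstein (CCE) metrics (see Definition \ref{def}) with conformal infinity $(\mathbb S^n,[\hat g])$, when $\hat g$ may be far from the round metric.

Graham and Lee \cite{GL} filled in every conformal class near the round one, and Lee \cite{Lee} extended their theorem to perturbations of any non-positively curved CCE metric. On $\mathbb S^3$, Pedersen \cite{Pe} and Hitchin \cite{Hi} found half conformally flat fillings of the Berger metrics and of the generalized Berger metrics, that is, the left invariant metrics on $\mathrm{SU}(2)$. Biquard \cite{Bi1} constructed an infinite dimensional family of half conformally flat fillings near the hyperbolic metric. For recent existence results for classes of positive Yamabe type on $\mathbb S^3$, see \cite{CG,Lo,MWYZ}.

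Less is known about uniqueness. It holds near the round class \cite{CGQ,CGJQ,CG}; see \cite{LQS} for the underlying curvature estimate and \cite{CYZ} for cylindrical boundaries. G.~Li \cite{Li1,Li2} asked whether the known fillings are globally unique. For ranges of homogeneous metrics he proved uniqueness among \emph{Hadamard} fillings, meaning simply connected ones of non-positive sectional curvature. He could drop this condition on the competitor only near the round metric. A general extension theorem for boundary symmetries, such as the one stated in \cite{An2}, would reduce the homogeneous case to ordinary differential equations. But boundary Killing fields do not always extend \cite{De}, and we use no such statement for the competitor.

Our main theorem removes both the condition on the competitor and the closeness to the round metric. We write $\chi(M)$ and $\tau(M)$ for the Euler characteristic and the signature.

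\begin{thm}\label{thmA}
Let $(N^4,h)$ be an oriented Hadamard CCE manifold with $W_h^+=0$. Let $(M^4,g)$ be any spin CCE manifold with the same oriented conformal infinity. Then
\begin{equation}\label{HT}
\int_M|W_g^+|^2\,dv_g\leq2\pi^2\big(2\chi(M)+3\tau(M)-2\big).
\end{equation}
If $2\chi(M)+3\tau(M)\leq2$, then $(M,g)$ is isometric to $(N,h)$. In particular, up to isometry, $h$ is the only CCE metric with this conformal infinity on the $4$-ball, or on any integral homology $4$-ball.
\end{thm}

No symmetry is assumed, so the theorem applies to Biquard's family. For homogeneous conformal infinities it gives the following. Here $\sigma_1,\sigma_2,\sigma_3$ is a left invariant orthonormal coframe of the unit sphere $\mathbb S^3$.

\begin{thm}\label{thmB}
If a generalized Berger metric $\hat g$ has a Hadamard CCE filling, then this filling is, up to isometry, the only CCE metric on the $4$-ball with conformal infinity $[\hat g]$. This is the case for
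\[
\hat g_\lambda=\lambda\sigma_1^2+\sigma_2^2+\sigma_3^2,\qquad \tfrac12\leq\lambda<\infty,
\]
where the filling is Pedersen's metric. It is also the case for all generalized Berger metrics in a neighborhood of $\{\hat g_\lambda:\lambda>\frac12\}$.
\end{thm}

The scalar curvature of $\hat g_\lambda$ is $8-2\lambda$, so the Yamabe constants in Theorem \ref{thmB} are not bounded below. Some restriction on $\lambda$ or on the topology is necessary, since for small $\lambda$ there are further fillings on a disc bundle \cite{PP}. We do not decide uniqueness on the ball for $\lambda<\frac12$.

Both theorems come from a comparison of volumes. For CCE metrics $g,h$ with the same conformal infinity, let $\rho$ denote the geodesic defining functions of a common boundary metric, and put
\[
V(g,h)=\lim_{\delta\to0}\big(\Vol_g\{\rho>\delta\}-\Vol_h\{\rho>\delta\}\big).
\]
This is the difference of the renormalized volumes.

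\begin{thm}\label{thmC}
Let $(N^{n+1},h)$ be a Hadamard CCE manifold, $n\geq3$. Every spin CCE manifold $(M,g)$ with the same conformal infinity satisfies $V(g,h)\geq0$. If $h$ has negative sectional curvature, then equality holds only when $(M,g)$ is isometric to $(N,h)$.
\end{thm}

In fact only the scalar curvature $R_g$ of the competitor matters for the inequality, and $h$ need not be conformally compact.

\begin{thm}\label{thmD}
Let $(N^{n+1},h)$ be a Hadamard manifold with $\Ric_h=-nh$, and let $(M^{n+1},g)$ be complete, connected and spin. Suppose that $K\subset M$ and $K'\subset N$ are compact smooth domains whose closed complements are isometric. Let $\varepsilon>-n(n+3)$ be a compactly supported continuous function with $R_g\geq-n(n+1)-\varepsilon$. Then
\[
\Vol_g(K)-\Vol_h(K')\geq-\int_M(Q-1)\,dv_g,\qquad Q=\Big(1+\frac{\varepsilon}{n(n+3)}\Big)^{\frac{n+3}{2}}.
\]
In particular, $R_g\geq-n(n+1)$ implies $\Vol_g(K)\geq\Vol_h(K')$.
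\end{thm}

These are non-compact relatives of Schoen's volume conjecture. Global results of this type were obtained in dimension three in \cite{BC,DKM,Mc}, and local ones in higher dimensions in \cite{HJS,DKM,KY}.

Section \ref{sec2} collects the background and two lemmas. In Section \ref{sec3} we prove Theorem \ref{thmD}. A map $f:M\to N$ and a point $y\in N$ determine a Dirac operator on $M$ with potential $t\exp_y^{-1}f$, and this operator has a zero mode $\psi_y$. We use a fixed point theorem to choose $f$ so that $f(x)$ is essentially the barycenter of the measure $|\psi_y(x)|^2dy$. The mass $w(x)$ of this measure then satisfies a differential inequality, which becomes sharp as $t\to\infty$. An entropy estimate controls the error at infinity. In Section \ref{sec4} we deduce the other three theorems.

Several ingredients are borrowed. Barycenter maps were used for volume comparison by Besson, Courtois and Gallot \cite{BCG}. The passage from a volume inequality to uniqueness through characteristic numbers follows \cite{BCG} and LeBrun \cite{LeB}. The Dirac operators are those of Callias \cite{Ca} and Witten \cite{Wi}, used in the spirit of Gromov and Lawson \cite{GrL}; their estimate by the trace norm of a differential appears for instance in \cite{BBHW}. The couplings that arise as $t\to\infty$ have the form familiar from the Schr\"odinger problem in optimal transport \cite{Leo}.

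\section{Preliminaries}\label{sec2}

Throughout, $m=n+1\geq4$.

\begin{defn}\label{def}
Let $M$ be the interior of a compact connected $m$-manifold $\overline M$ with boundary defining function $\rho$. A metric $g$ on $M$ is CCE if $\Ric_g=-ng$ and $\rho^2g$ extends to a $C^2$ metric on $\overline M$. The conformal class induced on $\partial M$ is the conformal infinity. We always assume that it contains a smooth metric $\hat g$.
\end{defn}

Let $g,h$ be CCE metrics with the same conformal infinity. The geodesic defining functions of $\hat g$ identify their collars, where $g=\rho^{-2}(d\rho^2+g_\rho)$ and $h=\rho^{-2}(d\rho^2+h_\rho)$. By \cite{CDLS,FG}, $g_\rho$ and $h_\rho$ are polyhomogeneous and
\begin{equation}\label{exp}
g_\rho-h_\rho=\rho^nk+O(\rho^{n+1/2}),\qquad\tr_{\hat g}k=0.
\end{equation}
This expansion may be differentiated by $\rho\partial_\rho$ and tangentially. In particular $V(g,h)$ exists.

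\begin{lem}\label{uc}
If $(N,h)$ is Hadamard and $k=0$, then $(M,g)$ and $(N,h)$ are isometric.
\end{lem}
\begin{proof}
Biquard's unique continuation theorem \cite{Bi2} states that if $k=0$, the metrics are isometric near the boundary. Einstein metrics are analytic and $N$ is simply connected, so this isometry extends to a Riemannian covering $N\to M$. The covering is injective outside a compact set, so it has no non-trivial deck transformation.
\end{proof}

Now let $(N,h)$ be any Hadamard manifold with $\Ric_h=-nh$. Its sectional curvatures lie in $[-n,0]$, so by elliptic regularity all covariant derivatives of the curvature are bounded. Put $K_\zeta=-\Rm(\cdot,\zeta)\zeta\geq0$. Let $\cK$ be the symmetric bilinear form on symmetric tensors with $\cK(\zeta\otimes\zeta,\beta)=\tr(K_\zeta\beta)$. It is non-negative on pairs of non-negative tensors. If $\beta\geq0$ has eigenvalues $\beta_i$, and $K_{ij}$ are the sectional curvatures in an eigenbasis, then
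\begin{equation}\label{amgm}
\cK(\beta,\beta)=\sum_{i\neq j}|K_{ij}|\beta_i\beta_j\geq nm(\det\beta)^{2/m}.
\end{equation}
This is the weighted arithmetic-geometric mean inequality, since $\sum_j|K_{ij}|=n$ for each $i$.

For $q,y\in N$ let $E_y=\frac12d(\cdot,y)^2$, $\zeta=\exp_q^{-1}y=-\nabla E_y(q)$ and $r=|\zeta|$. Let $\Pi:T_qN\to T_yN$ be parallel transport, let $L=L(q,y)$ be the differential of $\exp_y^{-1}$ at $q$, and let $j$ be the Jacobian of $\exp_q$ at $\zeta$. The comparison theorems and the expansion of Jacobi fields give
\begin{gather}
\nabla^2E_y\geq\Id,\qquad L^*L\leq\Id,\qquad1\leq j\leq e^{nr^2},\label{comp}\\
\nabla^2E_y=\Id+\tfrac13K_\zeta+O(r^3),\qquad\Pi^{-1}L=\Id-\tfrac16K_\zeta+O(r^3).\label{taylor}
\end{gather}
Distance spheres are convex, so their mean curvature $u$ satisfies $u'\geq n-u^2$. Hence $u\geq\sqrt n$ and
\begin{equation}\label{lap}
\tr(\nabla^2E_y-\Id)\geq\sqrt n\,r-n.
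\end{equation}
If $P:T_qN\to T_yN$ has operator norm at most $1$, then
\begin{equation}\label{coerc}
m-\la P,L\ra\geq c_0\big(\min(r^2,1)+m-\tr(\Pi^{-1}P)\big)
\end{equation}
with a uniform $c_0>0$. Indeed, the singular values of $L$ lie in $[0,1]$, so $m-\la P,L\ra\geq1-\det L$. The determinant is non-increasing along rays from $y$ and equals $1-\frac n6r^2+O(r^3)$. This bounds $\min(r^2,1)$. The remaining term is bounded because $|L-\Pi|=O(\min(r^2,1))$.

Let $\gamma$ be the standard Gaussian measure on $\R^m$, and let $H=\int\log\frac{d\pi}{d\gamma}\,d\pi\geq0$ be the relative entropy of a probability measure $\pi$. By Jensen's inequality,
\begin{equation}\label{DV}
\int F\,d\pi\leq H+\log\int e^F\,d\gamma .
\end{equation}
Taking for $F$ a multiple of an indicator function, we find for each $H_0$ a number $b>0$ such that
\begin{equation}\label{spread}
H\leq H_0\quad\Longrightarrow\quad\pi\{u:|u|\leq b,\ |\la u,e\ra|\geq b^{-1}\}\geq\tfrac12\quad\text{for all unit vectors }e.
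\end{equation}

The next lemma is well known.

\begin{lem}\label{lsi}
If $M$ has bounded geometry, then as $t\to\infty$, uniformly for $\int_Mu^2=1$,
\[
\int_Mu^2\log u^2\leq\frac1t\int_M|\nabla u|^2+\frac m2\log\frac t\pi-m+o(1).
\]
\end{lem}
\begin{proof}
On $\R^m$ this holds without error term; it is the logarithmic Sobolev inequality. Given $\delta>0$, it therefore holds with error $\delta$, for all $t$, for functions supported in small enough balls. Take a partition $\sum\phi_i^2=1$ subordinate to such balls, with $\sum|\nabla\phi_i|^2$ bounded. Let $m_i=\int\phi_i^2u^2$. Apply the inequality to $\phi_iu/\sqrt{m_i}$, multiply by $m_i$ and sum. Since $\int u^2\phi_i^2\log(\phi_i^2/m_i)\geq0$ by Jensen's inequality, the total error is at most $\delta+O(1/t)$.
\end{proof}

The following lemma produces the sharp constant. In it, $\cK$ is the form associated with any algebraic curvature tensor on $\R^m$ with non-positive sectional curvature and Ricci curvature $-n$. These forms make up a compact set.

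\begin{lem}\label{convex}
For every $a>1$ there is $\Lambda>0$ with the following property. Let $w\in[a^{-1},a]$, and let $\nu$ be a measure on $\R^m$ such that $\varphi(x)=\log\int e^{x\cdot y}d\nu(y)$ is finite on the ball $B_\Lambda$. Suppose that the mean of $\Delta\varphi$ over $B_\Lambda$ is at most $a$. Suppose also that the $y$-marginal of the measure $we^{x\cdot y-\varphi(x)}dx\,d\nu(y)$ on $B_\Lambda\times\R^m$ is at most Lebesgue measure. Then the mean of $\cK(D^2\varphi,D^2\varphi)$ over $B_\Lambda$ is at least $nm\,w^{2/m}-a^{-1}$.
\end{lem}
\begin{proof}
Suppose that this fails along a sequence $\Lambda\to\infty$. We may assume that $w$ and $\cK$ converge. Translating and rescaling $\nu$, we arrange that $\varphi(0)=0$ and $\nabla\varphi(0)=0$. The functions $\varphi_\Lambda(x)=\Lambda^{-2}\varphi(\Lambda x)$ are smooth, convex and non-negative on $B_1$, and $\int_{B_1}\Delta\varphi_\Lambda$ is bounded. Since $\varphi_\Lambda\leq x\cdot\nabla\varphi_\Lambda$, they are bounded in $L^1$. A subsequence converges, locally uniformly and in $W^{1,2}_{loc}$, to a convex function $\varphi_\infty$.

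The probability measure $e^{x\cdot y-\varphi(x)}d\nu(y)$ has mean $\nabla\varphi(x)$ and covariance $D^2\varphi(x)$. After we divide $x$ and $y$ by $\Lambda$, its variance is at most $a\Lambda^{-2}$ on average. So the condition on the marginal gives $(\nabla\varphi_\infty)_*(w\,dx)\leq dy$. By Alexandrov's theorem $\nabla\varphi_\infty$ is differentiable almost everywhere. Applying the last inequality to the images of small balls, we get $\det D^2\varphi_\infty\geq w$ almost everywhere.

For smooth $u$ and $\phi\in C_c^\infty(B_1)$, two integrations by parts and the symmetries of the curvature tensor give
\[
\int\phi\,\cK(D^2u,D^2u)=-\int\cK(D^2\phi,\nabla u\otimes\nabla u).
\]
Hence the left side has the same limit along $\varphi_\Lambda$ as along mollifications of $\varphi_\infty$. The Hessians of the mollifications are non-negative and converge almost everywhere to $D^2\varphi_\infty$. For $0\leq\phi\leq1$, Fatou's lemma and \eqref{amgm} show that the limit is at least $nm\,w^{2/m}\int\phi$. Letting $\phi$ increase to $1$ gives a contradiction.
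\end{proof}

\section{Volume Comparison with Non-positively Curved Einstein Metrics}\label{sec3}

In this section we prove Theorem \ref{thmD}. Identify $M\setminus K$ with $N\setminus K'$. Since $N\cong\R^m$, the identification extends to a smooth map $f_0:M\to N$, which is proper, Lipschitz and of degree $\pm1$. Let $B\subset N$ be an open geodesic ball with center $o$ containing $f_0(K)\cup K'$, and let $\Omega=f_0^{-1}(B)$. Then
\[
\cV:=\Vol(K)-\Vol(K')=\Vol(\Omega)-\Vol(B).
\]
We write $dx$ and $dy$ for the volume measures of $M$ and $N$. A fixed orthonormal frame identifies the tangent spaces of $N$ with $\R^m$.

The construction depends on a parameter $t\geq1$. Constants $C_0,c_0$ are independent of $t$ and of $B$. Constants $C$ are independent of $t$. The symbol $o(1)$ refers to $t\to\infty$ with all else fixed.

\subsection*{Zero modes and barycenters}
The space $\Lambda^*\mathbb C^m$ carries two anticommuting Clifford actions, $c(v)=v\wedge-\iota_v$ and $\hat c(v)=v\wedge+\iota_v$. Let $\mathrm{Spin}(m)$ act through $c$, and let $\mathcal S$ be the graded bundle associated with the spin structure of $M$. It has a skew-adjoint action $c$ of $TM$ and a parallel self-adjoint action $\hat c$ of $\R^m$. It is a sum of copies of spinor bundles, so its Dirac operator satisfies $D^2=\nabla^*\nabla+\frac14R_g$.

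Let $f:M\to N$ be equal to $f_0$ outside $\Omega$, and map $\Omega$ continuously into $\overline B$. It may jump across $\partial\Omega$. For $y\in\overline B$ put
\[
z=\exp_y^{-1}\circ f,\qquad z_0=\exp_y^{-1}\circ f_0,\qquad D_y=D+t\hat c(z).
\]
By a \emph{zero mode} we mean a finite tuple $\psi$ of elements of the $L^2$ kernel of $D_y$ with $\int|\psi|^2=1$. Inner products are summed over the tuple. Put $p=|\psi|^2$, and define $P:T_xM\to\R^m$ by
\[
p\,\la Pe,v\ra=-\la c(e)\hat c(v)\psi,\psi\ra,
\]
with $P=0$ where $p=0$. The operator $c(e)\hat c(v)$ is self-adjoint with norm $|e||v|$, so $P$ has operator norm at most $1$.

\begin{lem}\label{zero}
Zero modes exist. They satisfy
\begin{align}
\int_M|\nabla\psi|^2&=\int_M\big(t^2|z|^2-\tfrac14R_g\big)p,\label{kin}\\
\int_M\la P,dV\ra p&=2t\int_M\la z,V\ra p\label{stein}
\end{align}
for every Lipschitz map $V:M\to\R^m$. Where $f$ is smooth,
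\begin{equation}\label{boch}
\tfrac12\Delta p=|\nabla\psi|^2+\big(t^2|z|^2-t\la P,dz\ra+\tfrac14R_g\big)p.
\end{equation}
\end{lem}
\begin{proof}
Where $z$ is smooth,
\begin{equation}\label{square}
D_y^2=\nabla^*\nabla+\tfrac14R_g+t^2|z|^2+t\sum_ic(e_i)\hat c(\partial_iz).
\end{equation}
This gives \eqref{boch}. Applied to $z_0$, it shows that $D+t\hat c(z_0)$ has domain $\{\psi\in W^{1,2}:|z_0|\psi\in L^2\}$ and compact resolvent. Its graded index is $\pm\deg z_0=\pm1$ by the Callias index theorem \cite{Ca,Bu}. (The index is unchanged if we add a constant to $z_0$ to make its zeros non-degenerate and let $t\to\infty$. It then localizes at the zeros, as in Witten's proof of the Poincar\'e--Hopf theorem \cite{Wi}.) The operator $D_y$ is a bounded odd perturbation, so it has the same domain and index, and its kernel is non-zero.

The equation $D\psi=-t\hat c(z)\psi$ and the Lichnerowicz formula give \eqref{kin}. The same equation shows that the vector field $\sum_i\la c(e_i)\hat c(V)\psi,\psi\ra e_i$ has divergence $(2t\la z,V\ra-\la P,dV\ra)p$. The field and its divergence are integrable, which gives \eqref{stein}.
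\end{proof}

From now on let $\zeta=\zeta(x,y)=\exp_{f(x)}^{-1}y$, so that $|\zeta|=|z|$.

\begin{lem}\label{fixed}
For each $t$ there are a map $f$ as above, smooth in $\Omega$, and a measurable family of zero modes $\psi_y$, $y\in B$, such that $p(x,y)=|\psi_y(x)|^2$ satisfies
\begin{equation}\label{bar}
\int_B\zeta\,p\,dy=-t^{-2}\exp_{f(x)}^{-1}o\qquad\text{for }x\in\Omega.
\end{equation}
\end{lem}
\begin{proof}
Fix $t$. The potentials $z-z_0$ are uniformly bounded. By \eqref{square} for $z_0$, the unit vectors of all the kernels lie in one compact subset of $L^2$, so the kernels have bounded dimension. By elliptic estimates these vectors are also bounded in $C^\alpha(\overline\Omega)$.

For $f\in C(\overline\Omega,\overline B)$, let $\mathcal P(f,y)\subset C(\overline\Omega)$ be the set of densities $|\psi|^2$ of zero modes. It is a linear image of the set of non-negative operators of trace one on $\ker D_y$. Hence it is non-empty, compact and convex, and tuples of a fixed length suffice. By the compactness above, $\mathcal P$ has closed graph, and its values lie in a fixed compact convex set $\mathcal C\subset C(\overline\Omega)$ of non-negative functions.

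Let $\mathcal X$ be the set of measurable maps $y\mapsto p(\cdot,y)\in\mathcal C$. It is convex and weakly compact in $L^2(\Omega\times B)$. For $p\in\mathcal X$, let $f_p(x)$ be the minimum point of the uniformly convex function
\[
\int_BE_y\,p(x,y)\,dy+t^{-2}E_o.
\]
It lies in the convex set $\overline B$. Since $\mathcal C$ is equicontinuous, $p\mapsto f_p$ is continuous from $\mathcal X$ to $C(\overline\Omega,\overline B)$.

Assign to $p$ the set of $p'\in\mathcal X$ with $p'(\cdot,y)\in\mathcal P(f_p,y)$ for almost every $y$. This set is convex, and it is non-empty by measurable selection. The assignment has closed graph by Mazur's lemma, because $\mathcal P$ is upper semicontinuous with convex values. The Kakutani--Fan--Glicksberg theorem gives a fixed point $p$. Take $f=f_p$ and select the $\psi_y$ measurably. Then \eqref{bar} is the equation for the minimum.

Finally, if $f\in C^{l,\alpha}_{loc}(\Omega)$, then $\psi_y\in C^{l+1,\alpha}_{loc}$ uniformly in $y$. So $f\in C^{l+1,\alpha}_{loc}$ by \eqref{bar} and the implicit function theorem. Since $f\in C^\alpha$, it is smooth.
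\end{proof}

Fix such a solution for each $t$, and put
\[
d\mu=p\,dx\,dy\ \text{ on }M\times B,\qquad w(x)=\int_Bp(x,y)\,dy,\qquad\hat\zeta=\sqrt{2t}\,\zeta .
\]
The marginals of $\mu$ are $w\,dx$ and $dy$. Where $w(x)>0$, let $\pi_x$ be the law of $\hat\zeta$ under $w^{-1}p(x,y)\,dy$, and let $H(x)$ be its entropy relative to $\gamma$. Write $q=f_0(x)$ and $r=d(q,y)$. Define $\Theta=1$ for $x\in K$, and
\[
\Theta=\min(r^2,1)+m-\tr(\Pi^{-1}P)\qquad\text{for }x\notin K,
\]
where $\Pi$ is parallel transport from $q$ to $y$.

\subsection*{An estimate independent of the ball}

\begin{lem}\label{energy}
We have $t\int|\zeta|^2d\mu\leq C$ and $\int_{M\setminus\Omega}w=o(1)$. For large $t$,
\begin{equation}\label{E0}
\int_\Omega(w\log w-w+1+wH)\,dx+\int\Theta\,d\mu\leq C_0.
\end{equation}
Moreover $\mu\{r\geq\ell\}\leq\omega(\ell)+o(1)$, where $\omega$ is independent of $B$ and $\omega(\ell)\to0$ as $\ell\to\infty$.
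\end{lem}
\begin{proof}
Let $\alpha(s)=\exp_{f(x)}(s\zeta)$. Then
\[
\la z,z_0\ra=(E_q\circ\alpha)'(1)=\la\nabla E_q(f(x)),\zeta\ra+|\zeta|^2+\int_0^1(\nabla^2E_q-\Id)(\alpha',\alpha')\,ds.
\]
Let $A(x)\geq0$ be the integral of the last term against $2t\,p\,dy$. The first term on the right vanishes outside $\Omega$, and its integral is controlled by \eqref{bar} inside $\Omega$. So \eqref{stein} with $V=z_0$ gives
\begin{equation}\label{first}
2t\int|\zeta|^2d\mu+\int_MA=\int\la P,dz_0\ra\,d\mu+o(1).
\end{equation}
Since $|dz_0|\leq C_0$, the first assertion follows. For $x\notin\Omega$ we have $|\zeta|\geq d(y,\partial B)$. Hence $\int_{M\setminus\Omega}w\leq C\delta+C/(t\delta^2)$ for every $\delta>0$, which gives the second.

By the definition of $H$,
\[
wH+w\log w=\int_B\Big(\log p+\log j+t|\zeta|^2-\frac m2\log\frac t\pi\Big)p\,dy.
\]
Integrate over $M$ and apply Lemma \ref{lsi} to each $|\psi_y|$. With Kato's inequality, \eqref{kin} and \eqref{comp}, we obtain
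\begin{equation}\label{second}
\int_M(wH+w\log w)\leq2t\int|\zeta|^2d\mu-m\Vol(B)+o(1).
\end{equation}
Outside $\Omega$ we use $w\log w\geq-wu-e^{-u}$, with $u=d(q,B)^2+b\leq|\zeta|^2+b$. Letting $t\to\infty$ and then $b\to\infty$ shows that $\int_{M\setminus\Omega}w\log w\geq-o(1)$. Also $\int_\Omega(1-w)=\cV+o(1)$. Combining \eqref{first} and \eqref{second} therefore gives
\[
\int_\Omega(w\log w-w+1+wH+A)+\int_{x\notin K}\big(m-\la P,L(q,y)\ra\big)d\mu\leq\cV+C_0\int_Kw+o(1).
\]
The integral over $K$ is absorbed by the superlinear, non-negative function $w\log w-w+1$. Now \eqref{coerc} gives \eqref{E0}, and we also obtain $\int_\Omega A\leq C_0$.

Suppose that $H(x)\leq H_0$ and $d(f(x),q)\geq\ell-1$, with $\ell$ large. By \eqref{lap}, the non-negative form $\nabla^2E_q-\Id$ has an eigenvalue at least $c_0\ell$ at $f(x)$. Applying \eqref{spread} to the eigenvector, we get $A(x)\geq(c(H_0)\ell-o(1))w(x)$. Since $\mu\{|\zeta|\geq1\}\to0$,
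\[
\mu\{r\geq\ell\}\leq\frac{C_0}{H_0}+\frac{C_0}{c(H_0)\ell}+o(1).
\]
As $H_0$ is arbitrary, this proves the last assertion.
\end{proof}

\subsection*{The differential inequality}
In $\Omega$ choose a measurable polar decomposition $df=\beta U$. Here $U:T_xM\to T_{f(x)}N$ is an isometry and $\beta\geq0$ is symmetric. Put $T=t^{1/10}$ and
\begin{gather*}
e=\nabla\psi_y-t\,(U^*\zeta)\otimes\psi_y,\qquad\overline P=\int_BP\,p\,dy,\\
\Sigma=\int u\otimes u\,d\pi_x(u),\qquad\Sigma'=\int_{|u|\leq T}u\otimes u\,d\pi_x(u).
\end{gather*}
Let $\mathcal G\subset\Omega$ be the set where $w\geq T^{-1}$, $\tr\Sigma\leq T$ and $\int_B|e|^2dy\leq Tw$. Define
\[
\Gamma=1_{\mathcal G}\,w\,\cK(\Sigma',\Sigma')\geq0.
\]
Since $p$ and $pP$ are quadratic in $\psi_y$ with parallel coefficients,
\begin{equation}\label{gradp}
\nabla p=2t\,(U^*\zeta)\,p+O(|e||\psi_y|),\qquad\nabla(pP)=2t\,(U^*\zeta)\otimes pP+O(|e||\psi_y|).
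\end{equation}

\begin{lem}\label{diff}
In $\Omega$ we have
\begin{equation}\label{main}
2\Delta w\geq R_gw+\Gamma-o(1)\,w.
\end{equation}
Let $\Omega'\subset\Omega$ be compact. The functions $\int_B|e|^2dy$, $\Gamma$, $|\nabla w|$ and $w|df|$ are bounded in $L^1(\Omega')$. The functions $w(1-1_{\mathcal G})$, $\overline P-wU$ and $t^{-1/2}\nabla\overline P$ tend to zero in $L^1(\Omega')$.
\end{lem}
\begin{proof}
Differentiating \eqref{bar} gives
\begin{equation}\label{dbar}
\Big(\int_B\nabla^2E_y\,p\,dy+t^{-2}\nabla^2E_o\Big)\beta U=\int_B\zeta\otimes dp\,dy.
\end{equation}
Taking the inner product with $U$, we find
\begin{equation}\label{trbar}
\int_B\tr(\nabla^2E_y\,\beta)\,p\,dy\leq\int_B\la U^*\zeta,\nabla p\ra\,dy.
\end{equation}
We have $|e|^2=|\nabla\psi_y|^2+t^2|z|^2p-t\la U^*\zeta,\nabla p\ra$. With $L=L(f(x),y)$ we also have $dz=L\beta U$, so
\[
\la P,dz\ra=\la PU^*\beta^{1/2},L\beta^{1/2}\ra\leq\tfrac12\tr\beta+\tfrac12\tr(L^*L\beta)-\tfrac12|(PU^*-L)\beta^{1/2}|^2.
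\]
Integrate \eqref{boch} over $B$ and use these three relations. The result is
\begin{equation}\label{key}
\tfrac12\Delta w\geq\tfrac14R_gw+\int_B|e|^2dy+t\int_B\Big(\tr(G\beta)+\tfrac12|(PU^*-L)\beta^{1/2}|^2\Big)p\,dy,
\end{equation}
where $G=\nabla^2E_y-\frac12(\Id+L^*L)$. By \eqref{comp} and \eqref{taylor},
\[
G\geq0,\qquad G=\tfrac12K_\zeta+O(|\zeta|^3).
\]

Test \eqref{key} with a cut-off function and use $\int w=\Vol(B)$. This shows that each non-negative term on the right is bounded in $L^1(\Omega')$. By \eqref{gradp} and \eqref{bar}, $|\nabla w|\leq C/t+C\int|e||\psi_y|\,dy$, which is bounded in $L^1(\Omega')$. So is $w\tr\beta$, by \eqref{trbar}, \eqref{gradp} and Lemma \ref{energy}. Chebyshev's inequality gives $\int_{\Omega'\setminus\mathcal G}w\leq C/T$.

On $\mathcal G$ the bracket in \eqref{dbar} equals $w(\Id+O(T/t))$. By \eqref{gradp}, the right side of \eqref{dbar} equals $w(\Sigma U+O(Tt^{-1/2}))$. Thus
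\begin{equation}\label{beta}
\beta=\Sigma+O(Tt^{-1/2})\qquad\text{on }\mathcal G.
\end{equation}
Discarding the points $y$ with $|\hat\zeta|>T$, we obtain on $\mathcal G$
\[
t\int_B\tr(G\beta)\,p\,dy\geq\tfrac14w\,\cK(\Sigma',\Sigma)-CT^4t^{-1/2}w.
\]
Since $\Sigma\geq\Sigma'$, this proves \eqref{main} and the bound on $\Gamma$.

On $\mathcal G\cap\{H\leq H_0\}$ we have $\beta\geq c(H_0)\Id$ for large $t$, by \eqref{spread} and \eqref{beta}. Also $\int_{\Omega\cap\{H>H_0\}}w\leq C_0/H_0$, and $|L-\Id|\leq C|\zeta|$ in our frame. So the bound on the last term of \eqref{key} implies that $P-U\to0$ in $\mu$-measure over $\Omega'$. Since $P-U$ is bounded, it tends to zero in $L^2(\mu)$ there, and hence $\overline P-wU\to0$. Finally, \eqref{gradp} and \eqref{bar} give
\[
|\nabla\overline P|\leq Ct\int_B|\zeta||P-U|\,p\,dy+C\int_B|e||\psi_y|\,dy+C/t.
\]
By the Cauchy--Schwarz inequality this is $o(\sqrt t)$ in $L^1(\Omega')$.
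\end{proof}

We next bound $\Gamma$ from below, by blowing up at the scale $t^{-1/2}$.

\begin{lem}\label{gain}
Let $0\leq\phi\in C_c^\infty(\Omega)$ and $a>1$. Then, with $C$ independent of $a$,
\[
\int\phi\,\Gamma\geq nm\int_{\{w\leq a\}}\phi\,w^{1+2/m}-Ca^{2/m-1}-o(1).
\]
\end{lem}
\begin{proof}
Take $\Lambda$ from Lemma \ref{convex}. For a function $u$, let $[u](x)$ be the mean of $u(\exp_x(\hat x/\sqrt{2t}))$ over $|\hat x|<\Lambda$. Invariance of the Liouville measure gives $\int\phi\,[u]=\int[\phi]\,u$. Hence $\int\phi\,\Gamma=\int\phi\,[\Gamma]+o(1)$. Let $Z_t$ be the set of points of $\operatorname{supp}\phi$ at which
\[
a^{-1}\leq w\leq a,\qquad[w\tr\Sigma]\leq aw,\qquad[\Gamma]<w\big(nm\,w^{2/m}-2a^{-1}\big).
\]
The integral of $\phi w$ over the set where $w<a^{-1}$ or $[w\tr\Sigma]>aw$ is at most $C/a$. It therefore suffices to show that $\Vol(Z_t)\to0$. Suppose instead that $\Vol(Z_t)$ is bounded below along a sequence $t\to\infty$. We pass to subsequences without comment.

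\emph{Choice of centers.} Compare tensors at nearby points by radial parallel transport. By Lemma \ref{diff} and integration along geodesics, the functions of $x$
\[
[\,|w-w(x)|\,],\qquad[\,|wU-\overline P(x)|\,],\qquad[w(1-1_{\mathcal G})],\qquad t^{-1/2}\Big[\int_B|e||\psi_y|\,dy\Big]
\]
tend to zero in $L^1(\operatorname{supp}\phi)$. In the same way, the functions
\[
[\,|\nabla w|+w|df|\,],\qquad\sqrt t\,[\,w\,d(f,f(x))\,]
\]
are bounded in $L^1(\operatorname{supp}\phi)$. For the last one, note that $w\,d(f,f(x))$ vanishes at $x$ and has gradient at most $C|\nabla w|+w|df|$. So there are points $x_t\in Z_t$ at which the first four quantities tend to zero and the last two stay bounded.

Use normal coordinates $\hat x$ at $x_t$ and $\hat y$ at $f(x_t)$, both dilated by $\sqrt{2t}$, and write $\hat f$ for $f$ in these coordinates. On $B_\Lambda$, $w$ converges in $L^1$ to the constant $w_0=\lim w(x_t)$, and $1_{\mathcal G}\to1$ almost everywhere. The matrix $U$ converges almost everywhere to a constant orthogonal matrix, which we make the identity by an orthogonal change of $\hat x$. Since $|\hat f|\leq C\sqrt t$, the product $w\hat f$ is bounded in $W^{1,1}(B_\Lambda)$. So $w\hat f\to w_0f_\infty$ in $L^1$ and almost everywhere, for some $f_\infty\in L^1$.

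\emph{The limit.} Let $\kappa_{\hat x}$ be the measure $p(x,y)\,dy$ in the coordinate $\hat y$. For $\eta\in C_c(\R^m)$ put
\[
F_\eta(\hat x)=\int\eta(\hat y)e^{-\hat x\cdot\hat y}\,d\kappa_{\hat x}(\hat y),
\]
so that $|F_\eta|\leq Cw$. For $\hat y\in\operatorname{supp}\eta$, the quantity $U^*\hat\zeta-(\hat y-\hat f)$ is bounded by $C(1+|\hat f|)$, and it tends to zero uniformly in $\hat y$ for almost every $\hat x$. The functions $w(1+|\hat f|)$ are equi-integrable. Hence \eqref{gradp} gives
\[
\nabla F_\eta+\hat fF_\eta\to0\qquad\text{in }L^1(B_\Lambda).
\]
In particular $F_\eta$ is bounded in $W^{1,1}$. Using a countable dense family of functions $\eta$, we find that $\kappa_{\hat x}$ converges vaguely for almost every $\hat x$. The limit has mass $w_0$ for almost every $\hat x$, because $\int\!\!\int|\hat y|\,d\kappa_{\hat x}\,d\hat x$ is bounded.

The limits of the $F_\eta$ all solve $\nabla F=-f_\infty F$. On almost every line parallel to a coordinate axis, this is a linear ordinary differential equation with integrable coefficient. So a non-negative solution that is not zero is positive almost everywhere, and every other solution is a constant multiple of it. It follows that there is a measure $\nu$ such that, for almost every $\hat x$,
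\[
\kappa_{\hat x}\to w_0\,e^{\hat x\cdot\hat y-\varphi(\hat x)}\,\nu,\qquad\varphi(\hat x)=\log\int e^{\hat x\cdot\hat y}d\nu(\hat y).
\]
The convex function $\varphi$ is finite almost everywhere on $B_\Lambda$, hence everywhere.

Since $\int_Mp(x,y)\,dx=1$, the limit satisfies the condition on the marginal in Lemma \ref{convex}. The laws $\pi_x$ converge weakly to translates of $e^{\hat x\cdot\hat y-\varphi}\nu$. The second moments of these translates are at least the covariance $D^2\varphi$. By Fatou's lemma, the mean of $\Delta\varphi$ is at most $a$. Next,
\[
\cK(\Sigma',\Sigma')=\int\!\!\int_{|u|,|u'|\leq T}\la K_uu',u'\ra\,d\pi_x(u)\,d\pi_x(u')
\]
has a non-negative integrand. So $\liminf[\Gamma](x_t)$ is at least the mean of $w_0\,\cK(D^2\varphi,D^2\varphi)$, where $\cK$ is taken at $\lim f(x_t)$. By Lemma \ref{convex} this is at least $w_0(nm\,w_0^{2/m}-a^{-1})$. That contradicts $x_t\in Z_t$.
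\end{proof}

\subsection*{The flux at infinity}
Mollifying a distance function gives a proper smooth function on $N$ with bounded derivatives. Hence for small $\delta>0$ there is a compactly supported $\phi:N\to[0,1]$ with $|\nabla\phi|+|\nabla^2\phi|\leq C_0\delta$ that equals $1$ near $K'\cup f_0(K\cup\operatorname{supp}\varepsilon)$. We take $B$ to contain its support, and put $\tilde\phi=\phi\circ f_0$.

Testing \eqref{main} with $\tilde\phi$ produces the term $\int w\Delta\tilde\phi$. This term need not be small, because volume grows exponentially. The next lemma shows that it cancels the mass carried across the cut-off.

\begin{lem}\label{flux}
For every $\ell\geq1$,
\[
\Big|\int_N\phi-\int_M\tilde\phi\,w+\frac1n\int_Mw\,\Delta\tilde\phi\Big|\leq C_0\big(\delta\ell^2+\omega(\ell)\big)+o(1).
\]
\end{lem}
\begin{proof}
The constants in $O(\cdot)$ are here independent of $B$ and $\delta$. Let $\eta(r)$ be a cut-off function equal to $1$ for $r\leq1$ and to $0$ for $r\geq2$. Put $\xi=\nabla\phi(q)$, $v=\exp_q^{-1}y$ and
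\[
V(q,y)=\eta(r)\,\Pi\xi\in T_yN,\qquad J=\int\eta(r)\la v,\xi\ra\,d\mu .
\]
We have $|\phi(y)-\phi(q)-\eta\la v,\xi\ra|\leq C_0\min(\delta r^2,1)$. Integrating against $\mu$ and using Lemma \ref{energy}, we get
\begin{equation}\label{transport}
\Big|\int_N\phi-\int_M\tilde\phi\,w-J\Big|\leq C_0\big(\delta\ell^2+\omega(\ell)\big)+o(1).
\end{equation}

To compute $J$ we apply \eqref{stein} to $V(f_0(x),y)$, which vanishes unless $x\in\Omega\setminus K$. Differentiating the equation of parallel transport along a variation of geodesics gives, for $r\leq1$ and unit vectors $X$,
\begin{align*}
\Pi^{-1}\nabla^q_XV&=\nabla_X\xi+\tfrac12\Rm(v,X)\xi+O(\delta r^2),\\
\Pi^{-1}\nabla^y_{\Pi X}V&=\tfrac12\Rm(v,X)\xi+O(\delta r^2).
\end{align*}
The trace of $X\mapsto\Rm(v,X)\xi$ is $-\Ric(v,\xi)=n\la v,\xi\ra$.

The contraction $P'=\Pi^{-1}P$ satisfies $|P'-\Id|^2\leq2\Theta$. The symmetric part of $\Id-P'$ is non-negative with trace at most $\Theta$, and $\nabla\xi$ is symmetric. Therefore
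\[
\la P,d_xV\ra=\Delta\tilde\phi+\tfrac n2\eta\la v,\xi\ra+O(\delta\Theta).
\]
This also holds for $r\geq1$, where $\Theta\geq1$. By \eqref{E0},
\begin{equation}\label{left}
\int\la P,d_xV\ra\,d\mu=\int_Mw\,\Delta\tilde\phi+\frac n2J+O(\delta).
\end{equation}

For the other side of \eqref{stein}, fix $x$ and let $S=\nabla^yV(q,f(x))$. The vector $z$ is the parallel transport of $-\zeta$ from $f(x)$ to $y$. So
\[
-2t\la z,V\ra=2t\la\zeta,V(q,f(x))\ra+F(\hat\zeta),
\]
where $|F(u)|\leq C_0\delta|u|^2$ and $|F(u)-\la Su,u\ra|\leq Ct^{-1/2}|u|^3$. By \eqref{bar}, the first term contributes $o(1)$ to the integral. Apply \eqref{DV} to $\pm c_0\delta^{-1}(F-\tr S)$, with $c_0$ small enough for dominated convergence. For a small matrix $S'$, we have $\log\int e^{\la S'u,u\ra-\tr S'}d\gamma\leq C_0|S'|^2$. We obtain
\[
\Big|\int F\,d\pi_x-\tr S\Big|\leq C_0\big(\delta H+\delta^{-1}|S|^2\big)+o(1),
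\]
uniformly in $x$. In integrals against $\mu$ we may replace $S$ by $\nabla^yV(q,y)$, with error $o(1)$. This tensor is $O(\delta\Theta^{1/2})$, and its trace is $\frac n2\eta\la v,\xi\ra+O(\delta\Theta)$. By \eqref{E0},
\begin{equation}\label{right}
2t\int\la z,V\ra\,d\mu=-\frac n2J+O(\delta)+o(1).
\end{equation}
The left sides of \eqref{left} and \eqref{right} are equal. Hence $J=-\frac1n\int w\Delta\tilde\phi+O(\delta)+o(1)$, and \eqref{transport} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmD}]
The convex function $w^{1+2/m}$ lies above its tangent line at $Q^{m/(m+2)}$. That is,
\[
nm\,w^{1+2/m}\geq\big(n(n+3)+\varepsilon\big)w-2nQ.
\]
Hence $R_gw+nm\,w^{1+2/m}\geq2n(w-Q)$. Multiply \eqref{main} by $\tilde\phi$, integrate, and apply Lemma \ref{gain}. By \eqref{E0}, $\int_{\Omega\cap\{w>a\}}w\to0$ as $a\to\infty$, uniformly for large $t$. Since $a$ is arbitrary, we conclude that
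\[
\int_M\tilde\phi\,w-\frac1n\int_Mw\,\Delta\tilde\phi\leq\int_M\tilde\phi\,Q+o(1).
\]
We have $\int_M\tilde\phi-\int_N\phi=\cV$, and $\tilde\phi=1$ wherever $Q\neq1$. So Lemma \ref{flux} gives, as $t\to\infty$,
\[
\cV+\int_M(Q-1)\geq-C_0\big(\delta\ell^2+\omega(\ell)\big).
\]
Neither $C_0$ nor $\omega$ depends on $B$ or $\delta$. Let $\delta\to0$ and then $\ell\to\infty$.
\end{proof}

\section{Volume Minimality and Uniqueness of Conformally Compact Einstein Metrics}\label{sec4}

\begin{proof}[Proof of Theorem \ref{thmC}]
Let $\theta$ be a smooth function of $\rho/\delta$, equal to $0$ for $\rho\leq\delta$ and to $1$ for $\rho\geq2\delta$. Let $g^\delta=h+\theta(g-h)$ on the collar and $g^\delta=g$ elsewhere. This metric is Einstein outside the region $\{\delta\leq\rho\leq2\delta\}$, whose volume is $O(\delta^{-n})$.

Put $u=-\log\rho$, and let $A$ be the shape operator of the level sets of $u$. For a metric $\rho^{-2}(d\rho^2+g_\rho)$, the tangential Ricci endomorphism is $\rho^2\Ric(g_\rho)-\partial_uA-(\tr A)A$. The normal component is $-\partial_u\tr A-|A|^2$, and the mixed components are tangential derivatives of $A$, which gain a factor $\rho$. For $h$ we have $A=\Id+O(\rho)$. By \eqref{exp}, passing to $g^\delta$ adds $\frac12\partial_u(\theta\rho^n)k+O(\rho^{n+1/2})$ to $A$. Since $\tr k=0$, in the gluing region
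\begin{equation}\label{ric}
\Ric_{g^\delta}+n\,\Id=-\tfrac12(\partial_u^2\theta-n\partial_u\theta)\rho^nk+O(\rho^{n+1/2}),
\end{equation}
where $k$ is viewed as an endomorphism by means of $\hat g$. Thus $R_{g^\delta}+n(n+1)$ tends to zero uniformly and in $L^1$. By \eqref{exp}, the volume difference of $g^\delta$ and $h$ tends to $V(g,h)$. Applying Theorem \ref{thmD} to $g^\delta$ and letting $\delta\to0$ gives $V(g,h)\geq0$.

Now suppose that $h$ is negatively curved and $V(g,h)=0$. Lee's implicit function theorem \cite[Theorem A and its proof]{Lee} gives CCE metrics $h_s$ on $N$ with $h_0=h$, such that $\rho^2h_s$ is a smooth curve in $C^{2,\alpha}(\overline N)$ inducing $\hat g+sk$ on the boundary. For small $s$ they are negatively curved. Let $\theta_0$ be a fixed cut-off function supported in the collar and equal to $1$ for $\rho\leq\rho_0$. Put
\[
g_s^\delta=g^\delta+\theta_0(h_s-h),\qquad\varepsilon=-R_{g_s^\delta}-n(n+1).
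\]
Then $g_s^\delta=h_s$ for $\rho\leq\delta$, and $|\partial_s\varepsilon|\leq C\rho^n$ uniformly in $\delta$. Let $\mathcal L(g)=(R_g+n(n-1))\,dv_g$ and
\[
I_\delta(s)=\int_{\{\rho\geq\delta/2\}\subset N}\mathcal L(h_s)-\int_{\{\rho\geq\delta/2\}\subset M}\mathcal L(g_s^\delta).
\]
This equals $\int\varepsilon$ plus $2n$ times the volume difference. Since $2n(Q-1)=\varepsilon+O(\varepsilon^2)$, Theorem \ref{thmD} gives, as $\delta\to0$,
\[
I_\delta(s)\geq-C\int\varepsilon^2\geq-Cs^2-o(1).
\]
Also $I_\delta(0)\to2nV(g,h)=0$.

On $\{\rho\leq\rho_0\}$ we have $g_s^\delta=h_s+\theta(g-h)$. The part of $\mathcal L(g_s^\delta)-\mathcal L(h_s)$ that is linear in $\theta(g-h)$ is a divergence, because $h_s$ is Einstein. It integrates to a boundary term at $\rho=\rho_0$. The remainder and its $s$-derivatives are $O(\rho^{2n})$, which is integrable. Hence $|I_\delta''|\leq C$ uniformly in $\delta$, and it follows that $I_\delta'(0)\to0$.

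On the other hand, the boundary terms in the first variations of the two integrals cancel. By \eqref{ric},
\[
I_\delta'(0)=\int\Big\la\Ric_{g^\delta}-\tfrac12\big(R_{g^\delta}+n(n-1)\big)g^\delta,\ \partial_sh_s|_{s=0}\Big\ra\,dv_{g^\delta}\longrightarrow-\frac n2\int_{\partial N}|k|^2\,dv_{\hat g}.
\]
So $k=0$, and Lemma \ref{uc} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
For an oriented CCE $4$-manifold with renormalized volume $V(g)$, the Gauss--Bonnet and signature formulas \cite{An1} are
\[
\int_M\big(|W^+|^2+|W^-|^2\big)=8\pi^2\chi(M)-6V(g),\qquad\int_M\big(|W^+|^2-|W^-|^2\big)=12\pi^2\big(\tau(M)+\eta\big).
\]
Here $\eta$ depends only on the oriented conformal infinity. Add the two formulas, and subtract the corresponding identity for $N$, where $\chi=1$, $\tau=0$ and $W^+=0$. This gives
\[
\int_M|W_g^+|^2=2\pi^2\big(2\chi(M)+3\tau(M)-2\big)-3V(g,h).
\]
Now \eqref{HT} follows from the inequality in Theorem \ref{thmC}.

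If $2\chi(M)+3\tau(M)\leq2$, then $W_g^+=0$. The expansion of a CCE metric with $W^+=0$ is determined by $\hat g$ and the orientation \cite[Chapter 5]{FG}. Hence $k=0$, and Lemma \ref{uc} gives the isometry. Finally, an integral homology ball is spin and has $\chi=1$ and $\tau=0$ in either orientation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $(N,h)$ be a Hadamard filling of a generalized Berger metric. Li proved that for such a filling the action of $\mathrm{SU}(2)$ extends isometrically to $N$, fixes a point $p_0$, and is transitive on the geodesic spheres about $p_0$ (see \cite{Li1} and \cite[Section 2]{Li2}). So $\mathrm{SU}(2)$ acts on $T_{p_0}N$ as one factor of $\mathrm{Spin}(4)$. Orient $N$ so that this factor acts on the half-spinor space $S_+$ and acts trivially on $S_-$.

Suppose that $W_h^+\not\equiv0$. By analyticity there is a least $l\geq0$ with $\nabla^lW^+(p_0)\neq0$. The derivatives in this tensor commute, and the Bianchi identity $\delta W^+=0$ makes it symmetric in all its $S_+$ indices. It therefore lies in $\mathrm{Sym}^{l+4}S_+\otimes\mathrm{Sym}^lS_-$. This space has no non-zero invariant vector, a contradiction. Thus $W_h^+=0$, and Theorem \ref{thmA} gives uniqueness.

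Pedersen's metric \cite{Pe} with conformal infinity $[\hat g_\lambda]$ can be written, for $s\geq\sqrt\lambda$, as
\[
h=\frac{ds^2}F+4\lambda F\sigma_1^2+4s(s-\sqrt\lambda)(\sigma_2^2+\sigma_3^2),\qquad F=\frac{(s-\sqrt\lambda)(s^2+1-\lambda)}s.
\]
Put $b=\sqrt\lambda\,(1-\lambda)s^{-3}$. The three radial coordinate planes have curvatures $-\frac12F''=-1+b$, $-1-\frac b2$ and $-1-\frac b2$. So the non-zero half of the Weyl tensor has eigenvalues $2b,-b,-b$, and all sectional curvatures lie between $-1+b$ and $-1-\frac b2$. The number $b$ lies between $0$ and $\lambda^{-1}-1>-1$. Therefore $h$ is non-positively curved for $\lambda\geq\frac12$, and negatively curved for $\lambda>\frac12$. In the latter case, Lee's theorem provides negatively curved fillings of all nearby conformal classes.
\end{proof}

\end{document}
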